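\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=false]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cF{{\mathcal F}}
\def\cH{{\mathcal H}}
\def\cI{{\mathcal I}}
\def\cK{{\mathcal K}}
\def\cS{{\mathcal S}}
\def\cV{{\mathcal V}}
\def\cW{{\mathcal W}}
\def\gg{{\mathfrak g}}
\def\gn{{\mathfrak n}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Com}{Com}

\begin{document}
\pagestyle{plain}

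\title{Orbifolds and cosets of minimal $\cW$-algebras via Cramer's rule}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cW^k(\gg,e_{-\theta})$ be a minimal $\cW$-(super)algebra. We give a short proof of the theorem of Arakawa, Creutzig, Kawasetsu and Linshaw that its orbifolds by reductive groups, and its cosets by affine vertex algebras of reductive Lie algebras, are strongly finitely generated for generic $k$. The main step uses Cramer's rule to bound the degree of a correlation function, and no relation among the generators of the orbifold has to be computed. For orbifolds, the argument works at each level outside an explicit finite set that is independent of the group. For cosets, it works outside a countable set, which can be taken finite when the Lie algebra is abelian. The same argument shows that every reductive orbifold of a simple, positively graded, strongly finitely generated vertex superalgebra is strongly finitely generated.
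\end{abstract}

\maketitle

\section{Introduction}

A group $G$ of automorphisms of a vertex algebra $\cV$ determines the \emph{orbifold} $\cV^G$, and a subalgebra $\cA\subset\cV$ determines the \emph{coset} $\Com(\cA,\cV)$. By analogy with Hilbert's theorem on invariants, one asks whether these algebras are strongly finitely generated when $\cV$ is. There are two things to bound: the number of fields in a generator, and the number of derivatives. For an orbifold, the first bound comes from classical invariant theory. The second typically fails when $\cV$ is commutative, so it has to come from the operator products.

For free field algebras, the problem was solved by Linshaw and by Creutzig and Linshaw \cite{LI,LII,LIV,CLI}. Their method starts from the full orthogonal or symplectic group of automorphisms. The first and second fundamental theorems of invariant theory give classical generators and relations. An explicit calculation shows that the quantum correction to the first relation contains a generator with nonzero coefficient, and raising operators then eliminate all higher generators. To reach other reductive groups, one decomposes the free field algebra over this first orbifold and proves that the irreducible summands are $C_1$-cofinite. Large level limits carry the result over to affine vertex algebras and their cosets \cite{LIII,CLII}, to minimal $\cW$-algebras \cite{ACKL}, and to general $\cW$-algebras \cite{CLIII}.

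\subsection{Minimal $\cW$-algebras}
Let $\gg$ be a simple, finite-dimensional Lie (super)algebra with a nondegenerate, even, invariant, supersymmetric form $(\cdot|\cdot)$. Fix an $\mathfrak{sl}_2$-triple inducing a minimal gradation, and let $\gg^{\natural}$ be its centralizer. The algebra $\cW^k=\cW^k(\gg,e_{-\theta})$ of Kac and Wakimoto \cite{KW} contains an affine vertex (super)algebra of $\gg^{\natural}$, whose even zero modes integrate to a connected group $G^{\natural}_0$ of automorphisms. We give new proofs of the two general theorems of \cite{ACKL}.

\begin{thm}\label{thm:orbifold}
There is a finite set $\Sigma\subset\C$, given by \eqref{eq:sigma}, such that $(\cW^k)^G$ is strongly finitely generated for every $k\notin\Sigma$ and every reductive group $G$ of automorphisms of $\cW^k$ fixing the conformal vector. In particular, this holds for every reductive $G\subset G^{\natural}_0$.
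\end{thm}

By a \emph{reductive subalgebra} $\gg'\subset\gg^{\natural}$ we mean an even subalgebra that acts semisimply on $\gg$ and on which $(\cdot|\cdot)$ is nondegenerate. The second condition is imposed in Section 4 of \cite{ACKL}, and the first is what makes the group used there reductive. Let $V(\gg')\subset\cW^k$ be the corresponding affine vertex algebra.

\begin{thm}\label{thm:coset}
For every reductive subalgebra $\gg'\subset\gg^{\natural}$, the coset $\cC^k=\Com(V(\gg'),\cW^k)$ is strongly finitely generated for generic $k$, that is, for $k$ outside a countable set. If $\gg'$ is abelian, this set can be taken to be finite.
\end{thm}

\subsection{A Hilbert theorem}
Both results follow from Theorem \ref{thm:hilbert}, by which $\cV^G$ is strongly finitely generated whenever $\cV$ has finitely many strong generators with nondegenerate two-point functions. That theorem also covers simple vertex algebras (Corollary \ref{cor:simple}), as Linshaw anticipated in \cite{LII}.

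Here is the idea. Take a functional that vanishes on the decomposable elements of $\cV^G$, and form its correlation functions. They stay bounded when an invariant cluster of fields is moved to infinity. Now insert an auxiliary determinant of fields. By Cramer's rule, the result is a sum of terms in each of which a prescribed field forms an invariant pair with one auxiliary field. This gives a differential equation with constant coefficients, and the equation bounds the number of derivatives on the prescribed field.

This replaces the fundamental theorems for the classical groups, the calculation of quantum corrections, and the study of modules. From invariant theory we keep only Hilbert's finiteness theorem and Weyl's polarization theorem, which the earlier proofs also use. Theorem \ref{thm:orbifold} needs no deformation argument. For nonabelian cosets we use the large level limit of \cite{ACKL,CLII}, and identify the limit of the coset by counting dimensions. Our bounds on weights are not sharp, so they do not give the minimal generating sets that \cite{ACKL} finds in examples.

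The closest earlier argument is due to Riesen \cite{R}, who proved Corollary \ref{cor:simple} for \emph{finite} groups and even, integer-graded vertex algebras. The ideas of clearing poles, translating an invariant cluster, and inserting auxiliary fields all appear there. In particular, Lemma \ref{lem:assoc} and the degree bound in Lemma \ref{lem:cluster} are in Section 3 of \cite{R}. Dong, Ren and Wang \cite{DRW} shortened Riesen's derivative bound, again for finite groups, using mixed derivatives.

Riesen's bound rests on a sum over the elements of $G$, and it holds modulo $C_2(\cV^G)$. In that form it is false for reductive groups: in the $\C^*$-orbifold of the $bc$-system, every field $:(\partial^nb)c:$ is nonzero modulo $C_2$. The new ingredients here are the determinant in Lemma \ref{lem:cramer}, and the leading coefficient in Lemma \ref{lem:cluster}, which is available modulo $C_1$ and removes the determinant again.

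\subsection{The nongeneric set}
Section 4 of \cite{ACKL} also asserts a finer description of the exceptional levels in Theorem \ref{thm:coset}: all but finitely many are rational levels at which some simple ideal of $\gg'$ is at or below its critical level. We do not prove this refinement for nonabelian $\gg'$. In \cite{ACKL}, both the refinement and the finiteness of the exceptional set for orbifolds are deduced from a general specialization lemma. Example \ref{ex:family} shows that a lemma of that generality can give only a countable exceptional set, and it is stated with a countable set in later work, such as Section 2 of \cite{AL}. Theorem \ref{thm:coset} thus has the strength that the deformation method provides. Our proofs of finiteness for orbifolds and abelian cosets are independent of that lemma.

\section{Vertex algebras}

We use the notation $Y(a,z)=a(z)=\sum_n a_{(n)}z^{-n-1}$, and write $\partial$ for the translation operator; see \cite{K} for background. All vertex algebras are allowed to be super. We assume that they are graded by weight, with
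$$\cV=\bigoplus_{m\in\frac12\Z_{\geq0}}\cV[m],\qquad \cV[0]=\C1,\qquad \dim\cV[m]<\infty,$$
and $\cV[i]_{(n)}\cV[j]\subset\cV[i+j-n-1]$. No conformal vector is required. A vector or subspace is \emph{homogeneous} if it has a single weight and a single parity. Groups act rationally and preserve weight and parity. We write $\cV_+=\bigoplus_{m>0}\cV[m]$, and let $\epsilon:\cV\to\C$ be the functional with $\epsilon(1)=1$ and $\epsilon(\cV_+)=0$.

\subsection{Strong generation}
A graded subspace $S\subset\cV_+$ \emph{strongly generates} $\cV$ if the monomials $s^1_{(-n_1)}\cdots s^r_{(-n_r)}1$, with $s^i\in S$ and $n_i\geq1$, span $\cV$. Set
$$C_1(\cV)=\partial\cV+\operatorname{span}\{a_{(-1)}b \mid a,b\in\cV_+\}.$$
This space contains $a_{(-n)}b$ for all $a,b\in\cV_+$ and $n\geq1$. The following criterion is well known \cite{Li}.

\begin{lemma}\label{lem:c1}
$\cV$ is strongly finitely generated if and only if there is $m_0$ such that $\cV[m]\subset C_1(\cV)$ for all $m>m_0$.
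\end{lemma}

\begin{proof}
The condition is clearly necessary. Conversely, let $\cS$ be the span of the monomials in $S=\bigoplus_{0<j\leq m_0}\cV[j]$, and note that $\partial\cS\subset\cS$. Suppose that $m>m_0$ and that $\cS$ contains all vectors of weight less than $m$. It suffices to show that $\cS$ contains each vector $a_{(-n)}b$ of weight $m$, where $n\geq1$, $b\in\cV$, and $a=s_{(-l)}a'$ is a monomial. This is clear if $a'=1$. Otherwise $a_{(-n)}b$ is a linear combination of the vectors
$$s_{(-l-j)}a'_{(j-n)}b,\qquad a'_{(-l-n-j)}s_{(j)}b,\qquad j\geq0.$$
The former lie in $\cS$ by the assumption on lower weights, and the latter by induction on the length of $a$.
\end{proof}

\subsection{Correlation functions}
Fix finitely many homogeneous subspaces of $\cV$, and an even integer $p>0$ such that $(z-w)^p[a(z),b(w)]=0$ for all $a,b$ in these subspaces. A \emph{tensor of length $r$} is an element $t\in X_1\otimes\cdots\otimes X_r$, where each $X_i$ is one of the fixed subspaces. We put $\wt t=\sum_i\wt X_i$. For $t=a_1\otimes\cdots\otimes a_r$ and $z=(z_1,\dots,z_r)$, define
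$$F(t;z)=a_1(z_1)\cdots a_r(z_r)1,\qquad P(t;z)=\prod_{i<j}(z_i-z_j)^p\,F(t;z),$$
and extend linearly in $t$. We will use two standard facts.
\begin{enumerate}
\item[(P1)] By locality, permuting the factors of $t$ together with the variables changes $P(t;z)$ by at most a sign. Since any field can be moved next to the vacuum, $P(t;z)\in\cV[[z_1,\dots,z_r]]$.
\item[(P2)] If $\lambda:\cV\to\C$ is a functional supported on $\cV[m]$, then $\lambda P(t;z)$ is a homogeneous polynomial of degree $m-\wt t+p\binom r2$, possibly zero. It is zero if and only if $\lambda F(t;z)$ is, because the latter lies in the field $\C((z_1))\cdots((z_r))$.
\end{enumerate}
For a single variable $s$, write $z+s=(z_1+s,\dots,z_r+s)$. Associativity takes the following form.

\begin{lemma}\label{lem:assoc}
For tensors $t$ and $t'$, we have in $\cV((s))[[z,w]]$
$$P(t\otimes t';z+s,w)=\prod_{i,j}(s+z_i-w_j)^p\;Y\big(P(t;z),s\big)P(t';w).$$
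\end{lemma}

\begin{proof}
We may take $t=a_1\otimes\cdots\otimes a_r$. By locality,
$$\Theta(z)=\prod_{i<j}(z_i-z_j)^p\,a_1(z_1)\cdots a_r(z_r)$$
maps $\cV$ to $\cV[[z]][z_1^{-1},\dots,z_r^{-1}]$. Hence $\Theta(z+s)$ can be expanded in nonnegative powers of $z$. The coefficients are fields in $s$, local with respect to all fields of $\cV$, and $\Theta(z+s)1=e^{s\partial}P(t;z)$. Such a field is determined by its value on the vacuum (Theorem 4.4 of \cite{K}), so $\Theta(z+s)=Y(P(t;z),s)$. Now replace $z$ by $z+s$ in the identity $P(t\otimes t';z,w)=\prod_{i,j}(z_i-w_j)^p\,\Theta(z)P(t';w)$.
\end{proof}

\section{Orbifolds by reductive groups}\label{sect:hilbert}

Let a reductive group $G$ act on $\cV$ by automorphisms. For homogeneous $a,b\in\cV$ with $h=\wt a+\wt b$, define the $G$-invariant pairing
$$\langle a,b\rangle=\epsilon(a_{(h-1)}b),$$
which we take to be zero if $h\notin\Z$. We call a $G$-module $U$ \emph{paired} if there are homogeneous $G$-submodules $E,E'\subset\cV$ such that $U\cong E$ and $\langle\cdot,\cdot\rangle:E\times E'\to\C$ is perfect. The isomorphism need not preserve weight. For example, the trivial module is paired, with $E=E'=\C1$.

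\begin{thm}\label{thm:hilbert}
Suppose that $\cV$ is strongly generated by the sum of finitely many homogeneous $G$-submodules $U_1,\dots,U_l\subset\cV_+$, each of which is paired. Then $\cV^G$ is strongly finitely generated.
\end{thm}

Write $\cA=\cV^G$. Our tensors will have factors in the spaces $U_i$ and their partners $E_i,E_i'$. A \emph{$U$-tensor} is one whose factors all lie in the spaces $U_i$. If $t$ is $G$-invariant, all coefficients of $P(t;z)$ lie in $\cA$. For $m>0$, we say that a functional $\lambda:\cV\to\C$ is \emph{primitive of weight $m$} if it is $G$-invariant, is supported on $\cV[m]$, and vanishes on $C_1(\cA)$. Every functional on $\cA[m]$ extends to an invariant functional on $\cV[m]$. By Lemma \ref{lem:c1}, we must therefore show that primitive functionals of large weight are zero.

\subsection{The number of derivatives}

\begin{lemma}\label{lem:cluster}
Let $\lambda$ be primitive, and let $t,t'$ be invariant tensors of lengths $r,r'$. The polynomial $\lambda P(t\otimes t';z+s,w)$ has degree at most $prr'$ in $s$, and the coefficient of $s^{prr'}$ is
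$$\lambda P(t;z)\,\epsilon P(t';w)+\epsilon P(t;z)\,\lambda P(t';w).$$
\end{lemma}

\begin{proof}
For $a,b\in\cA$ we have
$$\lambda\big(Y(a,s)b\big)\in\lambda(a)\epsilon(b)+\epsilon(a)\lambda(b)+s^{-1}\C[s^{-1}].$$
If $a,b\in\cA_+$, this holds because $a_{(-n)}b\in C_1(\cA)$ for $n\geq1$. If $b=1$, it holds because $\lambda(e^{s\partial}a)=\lambda(a)$, and if $a=1$ it is trivial. Now apply $\lambda$ to Lemma \ref{lem:assoc}, where the product over $i,j$ is monic of degree $prr'$ in $s$.
\end{proof}

Let $U$ be one of the $U_i$, with partners $E,E'$. Choose a basis $x_1,\dots,x_n$ of $U$. Let $\bar x_1,\dots,\bar x_n$ be the corresponding basis of $E$, and let $y_1,\dots,y_n$ be the dual basis of $E'$. Since $E'\cong U^*$, the tensors
$$\omega=\sum_{i=1}^n x_i\otimes y_i,\qquad \Delta=(y_1\wedge\cdots\wedge y_n)\otimes(\bar x_1\wedge\cdots\wedge\bar x_n)$$
are invariant. Here $v_1\wedge\cdots\wedge v_n=\sum_{\sigma\in S_n}\sgn(\sigma)\,v_{\sigma(1)}\otimes\cdots\otimes v_{\sigma(n)}$, regardless of parity.

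\begin{lemma}\label{lem:cramer}
\begin{enumerate}
\item[(a)] $\epsilon P(\Delta;w)\neq0$.
\item[(b)] Let $t$ be an invariant tensor of length $r$ with first factor in $U$. Then $t\otimes\Delta=\theta_1+\cdots+\theta_n$, where $\theta_j$ is the product of $\omega$, placed in positions $1$ and $r+j$, with an invariant tensor in the other positions.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By (P1) and (P2), it suffices to show that $\epsilon$ does not annihilate
$$\sum_{\sigma,\tau\in S_n}\sgn(\sigma\tau)\;\bar x_{\sigma(1)}(u_1)\,y_{\tau(1)}(v_1)\cdots\bar x_{\sigma(n)}(u_n)\,y_{\tau(n)}(v_n)1.$$
Let $h=\wt E+\wt E'$. By the operator product expansion, $(u-v)^h\,\bar x_i(u)y_j(v)$ can be evaluated at $u=v$, where it is the scalar $\langle\bar x_i,y_j\rangle=\delta_{ij}$. If we multiply the sum by $\prod_j(u_j-v_j)^h$ and set $u_j=v_j$ for all $j$, we therefore obtain $n!$ times the vacuum.

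(b) For each index $a$ we have Cramer's rule, in the form
$$x_a\otimes(y_1\wedge\cdots\wedge y_n)=\sum_{i=1}^n x_i\otimes(y_1\wedge\cdots\wedge y_{a-1}\wedge y_i\wedge y_{a+1}\wedge\cdots\wedge y_n);$$
indeed, the terms with $i\neq a$ vanish. Expand the wedge on the right, and group the terms by the position $j$ to which its $a$-th entry is sent. After summation over $i$, the $j$-th group has the factor $\omega$. Writing $t=\sum_a x_a\otimes t_a$, we get $t\otimes\Delta=\sum_j\theta_j$, with $\omega$ in positions $1$ and $r+j$ of $\theta_j$. Finally, apply the equivariant projection onto invariant tensors. It fixes $t\otimes\Delta$, and since $\omega$ is invariant, it replaces each cofactor of $\omega$ by its invariant part.
\end{proof}

\begin{prop}\label{prop:bound}
For each $r\geq1$ there is $m_r$ such that $\lambda P(t;z)=0$ whenever $t$ is an invariant $U$-tensor of length $r$ and $\lambda$ is primitive of weight greater than $m_r$.
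\end{prop}

\begin{proof}
Let $\lambda$ be primitive of any weight. Form $\Delta$ from the first factor $U$ of $t$, and put
$$f(z)=\lambda P(t;z),\qquad \delta(w)=\epsilon P(\Delta;w),\qquad q=2p(r+2n),\qquad M=p\tbinom r2.$$
Apply (P1) and Lemma \ref{lem:cluster} to the tensor $\theta_j$ of Lemma \ref{lem:cramer}. When $z_1$ and $w_j$ are both translated by $s$, the polynomial $\lambda P(\theta_j;z,w)$ has degree less than $q$ in $s$. It is thus annihilated by $(\partial_{z_1}+\partial_{w_j})^q$. Summing over $j$, we see that $\lambda P(t\otimes\Delta;z,w)$ is annihilated by
$$D=\prod_{j=1}^n(\partial_{z_1}+\partial_{w_j})^q.$$
Since $D$ has constant coefficients, it also annihilates the coefficient of each power of $s$ in $\lambda P(t\otimes\Delta;z+s,w)$. By Lemma \ref{lem:cluster} again,
$$D\Big(f(z)\,\delta(w)+\epsilon P(t;z)\,\lambda P(\Delta;w)\Big)=0.$$
Apply $\partial_{z_1}^M$, which kills $\epsilon P(t;z)$ by (P2), and take the part of top degree in $w$. This gives
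$$\big(\partial_{z_1}^{M+nq}f\big)(z)\;\delta(w)=0.$$
By Lemma \ref{lem:cramer}(a), $f$ has degree less than $M+nq$ in $z_1$. By (P1), the same argument applies to each $z_i$. The total degree of $f$ is therefore bounded in terms of $r$, $p$ and $\max_i\dim U_i$. By (P2), this forces $f=0$ once the weight of $\lambda$ is large enough.
\end{proof}

\subsection{The number of fields}

\begin{lemma}\label{lem:weyl}
There is $d\geq1$ such that every invariant $U$-tensor of length greater than $d$ is a sum of tensors which, after a permutation of the factors, have the form $t'\otimes t''$ with $t'$ and $t''$ invariant and of positive length.
\end{lemma}

\begin{proof}
Regard $X=\bigoplus_iU_i$ as an ordinary $G$-module, and let $N=\dim X$. By Hilbert's theorem, $\Sym(X^{\oplus N})^G$ is generated in degree at most $d$, for some $d>N$. By Weyl's theorem (Theorem 2.5A of \cite{W}), the polarizations of these generators generate $\Sym(X^{\oplus r})^G$ for all $r\geq N$. For $r>d$, the quotient $\Sym(U_{i_1}\oplus\cdots\oplus U_{i_r})^G$ is then generated by multihomogeneous elements of degree at most $d$. Its component of multidegree $(1,\dots,1)$ is $(U_{i_1}\otimes\cdots\otimes U_{i_r})^G$, and the claim follows.
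\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hilbert}]
Let $\lambda$ be primitive of weight greater than $m_1,\dots,m_d$. We prove by induction on $\wt t$ that $\lambda F(t;z)=0$ for every $U$-tensor $t$. The coefficients of these series $F(t;z)$ span $\cV$, so it will follow that $\lambda=0$.

Since $\lambda$ is invariant, we may assume that $t$ is invariant. The case of length at most $d$ follows from $\lambda(1)=0$ and Proposition \ref{prop:bound}. By Lemma \ref{lem:weyl}, (P1) and (P2), we may therefore assume that $t=t'\otimes t''$, with $t',t''$ invariant and of lengths $r',r''>0$. By induction, $\lambda P(t';z)$ and $\lambda P(t'';w)$ vanish. Lemma \ref{lem:cluster} then gives
\begin{equation}\label{eq:strict}
\deg_s\lambda P(t;z+s,w)<pr'r''.
\end{equation}

On the other hand, let $a,b$ be homogeneous generators and let $j\geq0$. Then $a_{(j)}b$ has weight less than $\wt a+\wt b$, so it is a combination of normally ordered monomials in generators whose weights add up to less than $\wt a+\wt b$. On a given vector, each mode of such a monomial acts as a finite sum of products of modes of those generators. By the commutator formula and the induction hypothesis, the fields in $\lambda F(t;z,w)$ therefore supercommute. Moving each of them next to the vacuum shows that this homogeneous series has no negative powers, so it is a polynomial. Hence $\lambda P(t;z+s,w)$ is divisible by $\prod_{i,j}(s+z_i-w_j)^p$, which has degree $pr'r''$ in $s$. By \eqref{eq:strict}, it is zero.
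\end{proof}

The following consequence is not needed in the rest of the paper.

\begin{cor}\label{cor:simple}
If $\cV$ is simple and strongly finitely generated, and $G$ is reductive, then $\cV^G$ is strongly finitely generated.
\end{cor}

\begin{proof}
Let $\cI$ be the set of $v\in\cV$ with $\epsilon(b_{(n)}v)=0$ for all $b$ and $n$. It is stable under $\partial$, since $b_{(n)}\partial v=\partial(b_{(n)}v)+nb_{(n-1)}v$. It is stable under all modes, since by associativity $b_{(n)}a_{(m)}v$ is a finite sum of vectors of the form $c_{(j)}v$. Thus $\cI$ is an ideal not containing $1$, and so $\cI=0$. By skew-symmetry, each irreducible homogeneous $G$-submodule $E$ therefore pairs nontrivially with some irreducible homogeneous submodule $E'$, and this pairing is perfect by Schur's lemma. Finitely many such $E$ strongly generate $\cV$, so Theorem \ref{thm:hilbert} applies.
\end{proof}

\section{Orbifolds of minimal $\cW$-algebras}

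Let $\gg=\C f\oplus\gg_{-1/2}\oplus\gg_0\oplus\gg_{1/2}\oplus\C e$ be the minimal gradation. Normalize the form by $(\theta|\theta)=2$, and let $h^{\vee}$ be the corresponding dual Coxeter number. The form $(a|b)$ on $\gg^{\natural}$ and the form $(e|[u,v])$ on $\gg_{-1/2}$ are nondegenerate.

We need the following part of Theorem 5.1 of \cite{KW}. For $k\neq-h^{\vee}$, the algebra $\cW^k$ is freely generated by a conformal vector $L$ of central charge
$$c=\frac{k\operatorname{sdim}\gg}{k+h^{\vee}}-6k+h^{\vee}-4,$$
primary fields $J^a$ of weight $1$ for $a\in\gg^{\natural}$, and primary fields $Q^u$ of weight $3/2$ for $u\in\gg_{-1/2}$. The remaining nonnegative products are as follows.
\begin{enumerate}
\item[(W1)] $J^a_{(0)}J^b=J^{[a,b]}$ and $J^a_{(1)}J^b=B_k(a,b)1$, where $B_k(a,b)-k(a|b)$ is independent of $k$.
\item[(W2)] $J^a_{(0)}Q^u=Q^{[a,u]}$.
\item[(W3)] $Q^u_{(2)}Q^v=B'_k(u,v)1$, where the form $B'_k$ is a quadratic polynomial in $k$ whose leading coefficient is a nonzero multiple of $(e|[u,v])$.
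\item[(W4)] $Q^u_{(1)}Q^v$ and $Q^u_{(0)}Q^v$ are linear combinations of $J^a$, $\partial J^a$ and $L$, with coefficients that are polynomials of degree at most one in $k$, and of $:J^aJ^b:$, with constant coefficients.
\end{enumerate}
The leading coefficients of $B_k$ and $B'_k$ are nondegenerate, so the set
\begin{equation}\label{eq:sigma}
\Sigma=\{-h^{\vee}\}\cup\{k\in\C\mid B_k\text{ or }B'_k\text{ is degenerate}\}
\end{equation}
is finite.

\begin{proof}[Proof of Theorem \ref{thm:orbifold}]
The algebra $\cW^k$ is strongly generated by $\C L$ and the even and odd parts of $\cW^k[1]$ and $\cW^k[3/2]$. These are homogeneous $G$-submodules. The first is trivial, hence paired. For $k\notin\Sigma$, each of the others is perfectly paired with itself by $B_k$ or $B'_k$. Now apply Theorem \ref{thm:hilbert}.
\end{proof}

\section{Cosets of minimal $\cW$-algebras}

Let $\gg'\subset\gg^{\natural}$ be a reductive subalgebra, and let $G$ be the Zariski closure in $\operatorname{Aut}(\gg)$ of the group generated by $\exp(\operatorname{ad}\gg')$. It is reductive, since it acts faithfully and semisimply on $\gg$. It acts on $\cW^k$ through its action on the generators, and its invariants are the vectors killed by $J^a_{(0)}$ for all $a\in\gg'$. Hence $\cC^k$ consists of the $G$-invariant vectors killed by $J^a_{(n)}$ for all $a\in\gg'$ and $n\geq1$.

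\subsection{The large level limit}
We use the rescaling of \cite{ACKL}. Put $k=\hbar^{-2}$ for an indeterminate $\hbar$, and let $R\subset\C(\hbar)$ be the local ring of functions regular at $\hbar=0$. In the minimal $\cW$-algebra over $\C(\hbar)$, set
$$\tilde J^a=\hbar J^a,\qquad \tilde Q^u=\hbar^2Q^u,\qquad \tilde L=\hbar L.$$
By (W1)--(W4) and the formula for $c$, all coefficients in the operator products of these fields lie in $R$. Moreover, they all lie in $\hbar R$, apart from the scalars $\tilde J^a_{(1)}\tilde J^b$, $\tilde Q^u_{(2)}\tilde Q^v$ and $\tilde L_{(3)}\tilde L$.

The ordered monomials in these fields and their derivatives are therefore a basis of a vertex algebra $\cW_R$ over $R$, on which $G$ acts rationally, and
$$\cW_R/\hbar\cW_R\cong\cH\otimes\cF.$$
Here $\cH$ is the Heisenberg vertex algebra of $\gg'$ with the form $(\cdot|\cdot)$. The factor $\cF$ is freely generated by $\tilde L$, the $\tilde Q^u$, and the $\tilde J^a$ with $a$ orthogonal to $\gg'$. The pairings on $\cF[1]$ and $\cF[3/2]$ are given by the leading coefficients of $B_k$ and $B'_k$, and are nondegenerate. By Theorem \ref{thm:hilbert}, $\cF^G$ is strongly finitely generated.

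Let $\cK\subset\cW_R$ be the joint kernel of the operators $\tilde J^a_{(n)}$ for $a\in\gg'$ and $n\geq1$, and let $\cC_R=\cK^G$ be the coset over $R$.

\begin{lemma}\label{lem:limit}
Reduction modulo $\hbar$ gives an isomorphism $\cC_R/\hbar\cC_R\cong\cF^G$.
\end{lemma}

\begin{proof}
Since $\cW_R/\cK$ is torsion-free, $\cK/\hbar\cK$ embeds in $\cH\otimes\cF$. Its image is killed by the positive modes of $\cH$, so it lies in $\cF$. Thus $\rk\cK[m]\leq\dim\cF[m]$ for all $m$.

For the reverse inequality, extend scalars to $\C(\hbar)$ and choose a graded projection $\pi$ onto $\cK$. The Lie algebra $\gn=\gg'\otimes x\C[x]$ acts by the modes $J^a_{(n)}$ with $n\geq1$. To a homogeneous vector $v$, associate the linear map
$$U(\gn)\to\cK,\qquad u\mapsto\pi(uv).$$
If $v\neq0$, this map is nonzero, because a nonzero vector of lowest weight in $U(\gn)v$ lies in $\cK$. Since $U(\gn)$ and $\cH$ have the same graded dimension,
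$$\rk\cW_R[m]\leq\sum_{j\geq0}\dim\cH[j]\,\rk\cK[m-j]\leq\sum_{j\geq0}\dim\cH[j]\,\dim\cF[m-j]=\rk\cW_R[m].$$
So equality holds in each term, and $\cK/\hbar\cK\cong\cF$. The lemma follows because taking $G$-invariants is exact.
\end{proof}

\subsection{Specialization}

\begin{proof}[Proof of Theorem \ref{thm:coset}]
For $m\geq1$, consider the map of free $R$-modules of finite rank
$$\mu_m:\ \cC_R[m-1]\oplus\bigoplus_{0<i<m}\cC_R[i]\otimes_R\cC_R[m-i]\longrightarrow\cC_R[m],$$
given by $\partial$ on the first summand and by $a\otimes b\mapsto a_{(-1)}b$ on the others. By Lemmas \ref{lem:c1} and \ref{lem:limit}, there is $m_0$ such that $\mu_m$ is surjective modulo $\hbar$ for all $m>m_0$. By Nakayama's lemma, these maps are surjective.

Fix $m>m_0$. Each $\cC_R[i]$ is the kernel of a finite matrix of rational functions of $\hbar$, and $\cC^k[i]$ is the kernel of the specialized matrix. Such a matrix keeps its rank at all but finitely many points. Outside a finite set of nonzero values of $\hbar$, bases of the $\cC_R[i]$ for $i\leq m$ therefore specialize to bases of the $\cC^k[i]$, and $\mu_m$ remains surjective. At these values, $\cC^k[m]\subset C_1(\cC^k)$. The union of the finite sets over all $m>m_0$ is countable, and Lemma \ref{lem:c1} proves the first assertion.

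Now let $\gg'$ be abelian. For all but finitely many $k$, we have $k\notin\Sigma$ and $B_k$ is nondegenerate on $\gg'$. Then $V(\gg')$ is a nondegenerate Heisenberg vertex algebra whose zero modes vanish on $(\cW^k)^G$. A graded Heisenberg module that is bounded below is the tensor product of the Fock space with its vacuum space (Theorem 1.7.3 of \cite{FLM}), so
$$(\cW^k)^G\cong V(\gg')\otimes\cC^k.$$
For homogeneous $a,a'\in V(\gg')$ and $b,b'\in\cC^k$, we have
$$(\epsilon\otimes1)\big((a\otimes b)_{(-1)}(a'\otimes b')\big)=\langle a,a'\rangle\;b_{(-1-\wt a-\wt a')}b'.$$
Also, $\epsilon\otimes1$ commutes with $\partial$. It therefore maps $C_1((\cW^k)^G)$ into $C_1(\cC^k)$, and it is the identity on $\cC^k$. The second assertion now follows from Theorem \ref{thm:orbifold} and Lemma \ref{lem:c1}.
\end{proof}

\section{Remarks on the nongeneric set}

\begin{remark}
Suppose that $\gg$ is a Lie algebra other than $\mathfrak{sl}_2$. By Section 3 of \cite{AKMPP}, $B'_k(u,v)$ is a single quadratic polynomial in $k$ times $(e|[u,v])$, and this polynomial is divisible by the level of each minimal ideal of $\gg^{\natural}$. Hence $\Sigma$ has at most three elements, namely the critical level and the collapsing levels. For $\gg=\mathfrak{sl}_3$ the noncritical ones are $-1$ and $-3/2$. These are exactly the two exceptional values found by explicit calculation in \cite{ACL}.
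\end{remark}

Lemma 4.1 and Corollary 4.2 of \cite{ACKL} concern a family of vertex algebras depending on a parameter $\kappa$. They state that lifts of strong generators of the limit $\kappa\to\infty$ strongly generate every member of the family at which their operator product coefficients have no pole. The following example explains why we have not used this statement to shrink the exceptional set in Theorem \ref{thm:coset}.

\begin{example}\label{ex:family}
Regard $\C(\kappa)[x]$ as a commutative vertex algebra with $\partial=0$ and $\wt x=1$. Let $\cB$ be the free $\C[\kappa^{-1}]$-submodule with basis
$$x_n=x^n\prod_{j=1}^{n-1}(1-j/\kappa)^{j-n},\qquad n\geq0.$$
For $a,b\geq1$ we have
$$x_ax_b=x_{a+b}\prod_{j=1}^{a+b-1}(1-j/\kappa)^{\min(j,\,a,\,b,\,a+b-j)}.$$
Thus $\cB$ is a deformable family in the sense of \cite{ACKL}. Its limit at infinity is $\C[x]$, which is strongly generated by $x$, and all singular operator products vanish. But when $\kappa$ is a positive integer $j$, every product $x_ax_b$ with $a,b\geq1$ and $a+b>j$ is zero. So infinitely many members of the family are not finitely generated.
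\end{example}

This example does not contradict the finer description of the nongeneric set for the nonabelian cosets $\cC^k$. It shows that a proof of that description must use more than the strong finite generation of the limit.

\end{document}
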